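\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newcommand{\bK}{{\mathbb K}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bG}{{\mathbb G}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{HMXQ}{Question of Hacon, McKernan and Xu}

\begin{document}
\title[Failure of Polynomial Hurwitz Bounds]{Failure of Polynomial Hurwitz Bounds\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hacon, McKernan and Xu asked whether the number of birational automorphisms of a smooth projective variety of general type in positive characteristic is bounded by a polynomial in its volume. We show that it is not, in every characteristic $p>0$ and every dimension at least two. Truncated exponentials show that surfaces obey a linear bound when $p>250K^2$, a threshold that is optimal up to the constant.
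\end{abstract}

\maketitle

If $C$ is a smooth complex projective curve of genus $g\geq 2$, then by Hurwitz's theorem it has at most $42(2g-2)$ automorphisms. For a smooth projective variety $X$ of dimension $n$ the role of $2g-2$ passes to the volume
$$
\vol(X)=\limsup_{m\to\infty}\frac{n!\,h^0(X,mK_X)}{m^n},
$$
which equals $K_X^n$ when $K_X$ is ample. Suppose that $X$ is complex and of general type. Xiao \cite{Xi} proved $|\Bir(X)|\leq 42^2\vol(X)$ for surfaces. Hacon, McKernan and Xu \cite{HMX} proved $|\Bir(X)|\leq c_n\vol(X)$ in every dimension.

In positive characteristic wild ramification destroys the linear bound. For curves a polynomial one remains: by Stichtenoth's theorem \cite{St}, the number of automorphisms is at most a constant times $g^4$. Fermat hypersurfaces of degree $p^e+1$ carry large unitary groups, but in each dimension their orders are again polynomial in the volume. This led to the following problem, posed in the introduction of \cite{HMX}.

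\begin{HMXQ}
Given $n$, are there constants $c$ and $d$ such that $|\Bir(X)|\leq c\cdot\vol(X)^d$ for every smooth projective $n$-fold $X$ of general type over an algebraically closed field of any characteristic?
\end{HMXQ}

We answer it in the negative for all $n\geq 2$. For instance, in characteristic $2$ there are smooth surfaces with ample canonical class, arbitrarily large $K^2$, and more than $4^{\sqrt{K^2}}$ automorphisms.

The problem for surfaces was studied by Ballico \cite{Ba1,Ba2}. The second of these papers asserts a polynomial bound for $p$-subgroups. Our surfaces show that no such bound holds for all minimal surfaces of general type. Schr\"oer and Tziolas \cite{ST} constructed canonically polarised surfaces with large infinitesimal automorphism groups, but such group schemes contribute nothing to $\Bir(X)$. The work closest to our construction is that of Abramovich and Voloch \cite{AV}. They found forms of the additive group over $\bF_p(t)$ with very many rational points, in order to refute a uniform Mordell bound. Corollary~\ref{solutions} below is a close relative of their result. Our contribution there is a version that has a smooth canonically polarised model of small volume, for every $p$.

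The method of Section~\ref{s3} comes from the paper of Rumynin and Westaway \cite{RW} on integration of modules. They observed that an exponential truncated at degree $p-1$ respects products, provided that the operator is nilpotent of small enough order on each factor. They call modules with this property over-restricted. When its parameter is a scalar, the exponential integrates an automorphism of order $p$ to a one-parameter group, which a variety of general type cannot carry. The equation that gives the automorphisms of our surfaces can also be written with a truncated exponential, whose parameter is a suitable function.

The paper is arranged as follows. In Section~\ref{s1} we compare a truncated exponential with the Frobenius map on an over-restricted space of polynomials, and count the polynomials on which the two agree.

Section~\ref{s2} turns these polynomials into automorphisms. It contains our main result, Theorem~\ref{main}. For each power $Q\geq4$ of $p$ and each $s\geq 3$ it gives a smooth canonically polarised surface with $K^2<Q^{s+1}$ and at least $Q^{2^s}$ automorphisms. Corollary~\ref{answer} then settles the question.

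In Section~\ref{s3} we find what survives in large characteristic. The main result there is Theorem~\ref{hurwitz}, a linear bound for surfaces with $p>250\vol(X)$.

Section~\ref{s4} gives an upper bound valid for all $p$. It shows that $\log\log|\Bir(X)|$ has the largest possible order of magnitude for our surfaces. Examples are discussed in Section~\ref{s5} and the remaining questions in Section~\ref{s6}. The appendix, Section~\ref{app}, contains a lemma on equations of projective varieties.

\section{Truncated Exponentials}
\label{s1}
Throughout, $\bK$ is an algebraically closed field of characteristic $p>0$, and varieties are irreducible and defined over $\bK$.

Let $\partial$ be a $\bK$-linear derivation of a commutative $\bK$-algebra $A$. We say that $f\in A$ has {\em depth} at most $d$ if $\partial^{d+1}f=0$. The {\em truncated exponential} of $\partial$ is the linear map
$$
e^{T\partial}:A\rightarrow A[T],\qquad e^{T\partial}f=\sum_{k=0}^{p-1}\frac{T^k}{k!}\,\partial^kf .
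$$
Any element of $A$ may be substituted for $T$. The over-restricted condition of \cite{RW} asks for depth at most $(p-1)/2$, which is what a product of two factors requires. We need the following form of the argument in \cite[Proposition 2]{RW}.

\begin{lemma}\label{mult}
If $f_1,\ldots,f_r\in A$ have depths at most $d_1,\ldots,d_r$ and $d_1+\cdots+d_r<p$, then
$$
e^{T\partial}(f_1\cdots f_r)=(e^{T\partial}f_1)\cdots(e^{T\partial}f_r).
$$
\end{lemma}
\begin{proof}
For $k<p$ the Leibniz rule reads
$$
\frac{\partial^k(f_1\cdots f_r)}{k!}=\sum_{k_1+\cdots+k_r=k}\ \prod_{i=1}^r\frac{\partial^{k_i}f_i}{k_i!}.
$$
So the coefficients of $T^k$ on the two sides agree for $k<p$. The right side has degree at most $d_1+\cdots+d_r<p$ in $T$, so there are no other terms.
\end{proof}

Now let $A=\bK[t]$ and $\partial=d/dt$. Fix a power $Q>1$ of $p$ and an integer $s\geq 2$. For $\epsilon=(\epsilon_0,\ldots,\epsilon_{s-1})\in\{0,1\}^s$ put
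$$
t^{[\epsilon]}=t^{\epsilon_0}\,(t^{Q})^{\epsilon_1}\cdots(t^{Q^{s-1}})^{\epsilon_{s-1}}.
$$
These $2^s$ monomials are distinct. Let $V_s$ be their span. The polynomials in $V_s$ can have large degree, yet all of them have depth at most $1$. Put $H=t^{Q^s}-t$.

\begin{prop}\label{frob}
The solutions $f\in V_s$ of the equation
$$
e^{H\partial}f=f^Q
$$
form an additive group of order $Q^{2^s}$.
\end{prop}
\begin{proof}
Both sides are additive in $f$. The element $t$ has depth $1$ and $e^{H\partial}t=t+H=t^{Q^s}$. For $i\geq1$ the element $t^{Q^i}$ has depth $0$ and is fixed by $e^{H\partial}$. By Lemma~\ref{mult},
$$
e^{H\partial}\,t^{[\epsilon]}=(t^{Q})^{\epsilon_1}\cdots(t^{Q^{s-1}})^{\epsilon_{s-1}}(t^{Q^s})^{\epsilon_0}=\big(t^{[\sigma\epsilon]}\big)^Q,
$$
where $\sigma\epsilon=(\epsilon_1,\ldots,\epsilon_{s-1},\epsilon_0)$ is the cyclic shift. Hence $f=\sum_\epsilon c_\epsilon t^{[\epsilon]}$ is a solution if and only if
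$$
c_\epsilon=c_{\sigma\epsilon}^{\,Q}\quad\text{for all }\epsilon .
$$
On a $\sigma$-orbit of length $l$ these equations say that one coefficient is an arbitrary element of $\bF_{Q^l}$ and determines the others. The lengths of the orbits add up to $2^s$.
\end{proof}

Since the exponential stops after its linear term, the equation in Proposition~\ref{frob} can be rewritten without derivatives. Put
\begin{equation}\label{qa}
q=Q^{s-1},\qquad a=\frac{q-1}{Q-1}=1+Q+\cdots+Q^{s-2}.
\end{equation}

\begin{cor}\label{solutions}
The pairs $(u,v)$ of polynomials of degree at most $a$ that satisfy
\begin{equation}\label{curve}
u^Q+tv^Q=u+t^qv
\end{equation}
contain an additive group $\Gamma$ of order $Q^{2^s}$.
\end{cor}
\begin{proof}
Every $f\in V_s$ is uniquely of the form $f=u^Q+tv^Q$ with $u,v\in V_{s-1}$. The polynomials $u$ and $v$ depend additively on $f$ and have degree at most $a$. Since $\partial f=v^Q$ and $\partial^2f=0$,
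$$
e^{H\partial}f=f+Hv^Q=u^Q+t^{Qq}v^Q=(u+t^qv)^Q .
$$
Thus $e^{H\partial}f=f^Q$ is equivalent to \eqref{curve}, and Proposition~\ref{frob} applies.
\end{proof}

\section{Surfaces with Many Automorphisms}
\label{s2}
We keep the notation \eqref{qa}. Equation \eqref{curve} defines an affine surface in the variables $t,u,v$, and $\Gamma$ acts on it by translations. We now compactify this surface.

Let $P$ be the quotient of $(\bA^2\setminus0)\times(\bA^3\setminus0)$ by the free action of $\bG_m^2$ for which the coordinates $(t_0,t_1;x,y,z)$ have bidegrees
$$
\deg t_0=\deg t_1=(1,0),\qquad \deg x=\deg y=(a,1),\qquad \deg z=(0,1).
$$
The map $(t_0:t_1)$ makes $P$ a $\bP^2$-bundle over $\bP^1$. Let $F$ be the class of a fibre and $h$ the class of $\{x=0\}$. Then $\{z=0\}$ has class $h-aF$. Clearly $F^2=0$ and $h^2F=1$. Since $x,y,z$ have no common zero, $h^2(h-aF)=0$. The canonical class is minus the sum of the five coordinate divisors. Therefore
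\begin{equation}\label{chow}
h^3=a,\qquad K_P=-3h+(a-2)F .
\end{equation}
The sections $x,y,t_0^az,t_1^az$ of $h$ have no common zero, and they embed each fibre. So $h$ and $F$ together define a finite morphism $P\rightarrow\bP^3\times\bP^1$. It follows that $\alpha h+\beta F$ is ample for all positive integers $\alpha,\beta$.

Consider the polynomial
$$
\Phi=t_0x^Q+t_1y^Q-(t_0^qx+t_1^qy)\,z^{Q-1}.
$$
It is bihomogeneous because $Qa+1=q+a$. Let $S=S_{Q,s}\subset P$ be its zero scheme, a divisor of class $Qh+F$.

\begin{theorem}\label{main}
Let $Q\geq4$ be a power of $p$ and let $s\geq3$. The surface $S=S_{Q,s}$ has the following properties.
\begin{enumerate}
\item It is smooth, projective and irreducible.
\item Its canonical class is ample, and $K_S^2=(Q-3)(Q^s-2Q-3)$.
\item The group $\Aut(S)$ contains an elementary abelian $p$-group of order $Q^{2^s}$.
\end{enumerate}
\end{theorem}
\begin{proof}
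(1) Both $Q$ and $q$ are divisible by $p$, so
$$
\frac{\partial\Phi}{\partial t_0}=x^Q,\quad
\frac{\partial\Phi}{\partial t_1}=y^Q,\quad
\frac{\partial\Phi}{\partial x}=-t_0^qz^{Q-1},\quad
\frac{\partial\Phi}{\partial y}=-t_1^qz^{Q-1}.
$$
These have no common zero on $(\bA^2\setminus0)\times(\bA^3\setminus0)$. The latter is a $\bG_m^2$-torsor over $P$, so $S$ is smooth. As an ample divisor on a smooth projective threefold, $S$ is connected, hence irreducible.

(2) By adjunction and \eqref{chow}, $K_S$ is the restriction of
$$
(Q-3)h+(a-1)F .
$$
This class is ample, since $Q\geq4$ and $a\geq Q+1$. Further,
\begin{align*}
K_S^2&=\big((Q-3)h+(a-1)F\big)^2(Qh+F)\\
&=(Q-3)^2(Qa+1)+2Q(Q-3)(a-1)\\
&=(Q-3)\big(Q(Q-1)a-Q-3\big).
\end{align*}
It remains to substitute $Q(Q-1)a=Q^s-Q$.

(3) Let $(u,v)$ belong to the group $\Gamma$ of Corollary~\ref{solutions}. Homogenise it to a pair of forms $U=t_0^au(t_1/t_0)$ and $V=t_0^av(t_1/t_0)$ of degree $a$. The substitution
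$$
(t_0,t_1;x,y,z)\longmapsto(t_0,t_1;\,x+Uz,\,y+Vz,\,z)
$$
preserves bidegrees, and in this way $\Gamma$ acts on $P$. The substitution sends $\Phi$ to
$$
\Phi+\big(t_0U^Q+t_1V^Q-t_0^qU-t_1^qV\big)z^Q .
$$
The expression in brackets vanishes by \eqref{curve}. Hence $\Gamma$ preserves $S$.

In the chart $t_0=z=1$, $t_1=t$, the surface $S$ contains the points $(t,0,0)$ for all $t\in\bK$. The element $(u,v)$ sends such a point to $(t,u(t),v(t))$. So the action of $\Gamma$ on $S$ is faithful.
\end{proof}

Let $Q_p$ be the least power of $p$ that is at least $4$. Thus $Q_2=4$, $Q_3=9$ and $Q_p=p$ for $p\geq5$. Put
$$
\gamma_p=\frac{\log2}{\log Q_p}.
$$

\begin{cor}\label{answer}
For every prime $p$ and every $n\geq2$ there is a constant $\kappa>0$ with the following property. Over every algebraically closed field of characteristic $p$ there are smooth projective $n$-folds $X$ with ample canonical class and arbitrarily large volume such that
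$$
|\Aut(X)|\geq\exp\big(\kappa\cdot\vol(X)^{\gamma_p}\big).
$$
In particular, the question of Hacon, McKernan and Xu has a negative answer for all $n\geq2$, even if $c$ and $d$ are allowed to depend on $p$.
\end{cor}
\begin{proof}
Let $Q=Q_p$ and let $C$ be a smooth projective curve of genus $2$. The variety $X=S_{Q,s}\times C^{n-2}$ has ample canonical class. By Theorem~\ref{main},
$$
\vol(X)=2^{n-3}n!\,K_S^2<2^{n-3}n!\,Q^{s+1},\qquad \log|\Aut(X)|\geq2^s\log Q .
$$
Since $(Q^{s+1})^{\gamma_p}=2^{s+1}$, the required inequality holds with $\kappa$ independent of $s$. The volume tends to infinity with $s$.
\end{proof}

\section{Large Characteristic}
\label{s3}
We now use Lemma~\ref{mult} with a scalar parameter. Passing from a unipotent element to a one-parameter subgroup by the truncated logarithm is a device of Nori \cite{No} and Serre \cite{Se}. Our task is to show that this subgroup preserves a given variety.

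\begin{prop}\label{integrate}
Let $W\subseteq\bP^N$ be a non-degenerate projective variety of dimension $n\geq1$ and degree $D$, and let $V$ be the space of linear forms on $\bP^N$. Suppose that
$$
p>(n^2+2n+2)\,D .
$$
If $g\in\GL(V)$ has order $p$ and preserves $W$, then there is a homomorphism of algebraic groups $\bG_a\rightarrow\GL(V)$, $T\mapsto g_T$, such that $g_1=g$ and every $g_T$ preserves $W$.
\end{prop}
\begin{proof}
Let $A=\Sym V$ and let $I\subset A$ be the homogeneous ideal of $W$. By Lemma~\ref{equations}, there is an integer $r\geq1$ with $rN<p$ such that $W$ is an irreducible component of the zero set $B$ of $I_r$.

The element $g$ is unipotent, so $(g-1)^{N+1}=0$. As $N<p$, we can define
$$
\xi=\sum_{k=1}^{N}\frac{(-1)^{k-1}}{k}(g-1)^k,\qquad g_T=\sum_{k=0}^{N}\frac{T^k}{k!}\,\xi^k .
$$
Then $\xi^{N+1}=0$. The usual power series identities, taken modulo terms of degree $N+1$, involve only denominators prime to $p$. They give $g_1=g$ and $g_Tg_{T'}=g_{T+T'}$.

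Extend $g_T$ to an automorphism of $A$, and extend $\xi$ to a derivation $\partial$ of $A$. Every element of $V$ has depth at most $N$, and $rN<p$. By Lemma~\ref{mult}, $g_T$ coincides with $e^{T\partial}$ on $A_r$.

Let $f\in I_r$. The image of $g_Tf=e^{T\partial}f$ in $A_r/I_r$ is a polynomial in $T$ of degree less than $p$. It vanishes at the $p$ points of $\bF_p$, where $g_T$ is a power of $g$. So it is zero.

Thus $\bG_a$ preserves $I_r$, and hence $B$. Being connected, it preserves each irreducible component of $B$, in particular $W$.
\end{proof}

We shall use the finiteness theorem of Martin-Deschamps and Lewin-M\'en\'egaux \cite{ML}: in any characteristic, a variety admits only finitely many separable dominant rational maps to a given smooth projective variety $X$ of general type. In particular, $\Bir(X)$ is finite.

Suppose that $|mK_X|$ defines a birational map onto a variety $W\subseteq\bP^N$. Pull-back of pluricanonical forms makes $\Bir(X)$ act on $V=H^0(X,mK_X)$. This action preserves $W$ and is faithful on $W$. The part of degree $j$ of the coordinate ring of $W$ embeds into $H^0(X,jmK_X)$. Comparing the growth in $j$, we get
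\begin{equation}\label{degree}
\deg W\leq m^n\vol(X),\qquad n=\dim X .
\end{equation}

\begin{cor}\label{tame}
Let $X$ be a smooth projective $n$-fold of general type such that $|mK_X|$ defines a birational map. If $p>(n^2+2n+2)\,m^n\vol(X)$, then $|\Bir(X)|$ is prime to $p$.
\end{cor}
\begin{proof}
Suppose that $g\in\Bir(X)$ has order $p$. By \eqref{degree} and Proposition~\ref{integrate}, the action of $g$ on $W$ is part of an action of $\bG_a$. The elements of $\bG_a$ that act trivially on $W$ form a closed subgroup. It has finite index, since $\Bir(W)\cong\Bir(X)$ is finite. So it is all of $\bG_a$. Hence $g$ acts trivially on $W$, a contradiction.
\end{proof}

For surfaces one can take $m=5$ in every characteristic, by Ekedahl's theorem \cite{Ek}. The deduction of a linear bound from tameness follows the well-known argument in characteristic zero \cite{Al,HMX}. It uses the following theorem of Alexeev \cite{Al}; see also Hacon and Kov\'acs \cite{HK}, where independence of the field is explicit. There is an absolute constant $\delta>0$ such that
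$$
(K_Y+\Delta)^2\geq\delta
$$
for every projective log canonical surface pair $(Y,\Delta)$ over an algebraically closed field, with $K_Y+\Delta$ ample and all coefficients of $\Delta$ in $\{1-1/e\mid e=1,2,\ldots\}$.

\begin{theorem}\label{hurwitz}
Let $X$ be a smooth projective surface of general type. If $p>250\vol(X)$, then $|\Bir(X)|$ is prime to $p$ and
$$
|\Bir(X)|\leq\delta^{-1}\vol(X).
$$
\end{theorem}
\begin{proof}
The first statement is Corollary~\ref{tame} with $n=2$ and $m=5$.

The group $G=\Bir(X)$ acts faithfully and regularly on the canonical model $X'$ of $X$. This model has canonical singularities, $K_{X'}$ is ample, and $K_{X'}^2=\vol(X)$. Let $\pi:X'\rightarrow Y=X'/G$ be the quotient. Since $|G|$ is prime to $p$, the ramification formula gives
$$
K_{X'}=\pi^*(K_Y+\Delta),\qquad \Delta=\sum_i\Big(1-\frac1{e_i}\Big)\Delta_i,
$$
where $e_i$ is the ramification index over the branch curve $\Delta_i$. A Galois cover of degree prime to $p$ with such a formula is log canonical if and only if its base pair is \cite[Corollary 2.43]{Ko}. So $(Y,\Delta)$ is log canonical. As $\pi$ is finite, $K_Y+\Delta$ is ample. Therefore
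$$
\vol(X)=|G|\cdot(K_Y+\Delta)^2\geq\delta\,|G| .\qedhere
$$
\end{proof}

\section{Arbitrary Characteristic}
\label{s4}
To measure how large the groups of Theorem~\ref{main} are, we need an upper bound with no restriction on $p$. A standard application of B\'ezout's theorem provides one.

\begin{prop}\label{upper}
Let $X$ be a smooth projective $n$-fold of general type such that $|mK_X|$ defines a birational map. Put $D=m^n\vol(X)$. Then
$$
|\Bir(X)|\leq D^{(n+2)(D+n)} .
$$
\end{prop}
\begin{proof}
Let $V$ and $W$ be as in \eqref{degree}. Since $W$ is non-degenerate, $\dim V\leq\deg W+n\leq D+n$. A general projection of $W$ gives sections $s_0,\ldots,s_{n+1}\in V$ that define a birational map $\psi$ from $X$ to a hypersurface $Y=\{R=0\}\subset\bP^{n+1}$, with $\deg R\leq D$.

Let $Z$ be the set of tuples $\sigma=(\sigma_0,\ldots,\sigma_{n+1})\in V^{n+2}$, nonzero and taken up to a scalar, such that $R(\sigma)=0$. It is a closed subset of a projective space of dimension less than $(n+2)(D+n)$, defined by forms of degree at most $D$. By B\'ezout's theorem \cite[Example 12.3.1]{Fu}, it has at most $D^{(n+2)(D+n)}$ irreducible components.

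Each $\sigma\in Z$ defines a rational map $X\dashrightarrow Y$. Let $Z^\circ$ be the set of those $\sigma$ for which this map is dominant and separable. Regard the $\sigma_i$ as rational functions, and let $\partial_1,\ldots,\partial_n$ be a basis of the derivations of $\bK(X)$ over $\bK$. Then $\sigma\in Z^\circ$ if and only if the matrix with rows $\sigma,\partial_1\sigma,\ldots,\partial_n\sigma$ has rank $n+1$ over $\bK(X)$. So $Z^\circ$ is open in $Z$.

By the finiteness theorem, the points of $Z^\circ$ define only finitely many maps. The tuples defining the same map as a given tuple $\tau$ form a closed subset, cut out by the equations $\sigma_i\tau_j=\sigma_j\tau_i$. Hence the map is constant on each irreducible component of $Z^\circ$.

For $g\in\Bir(X)$ the tuple $(g^*s_0,\ldots,g^*s_{n+1})$ lies in $Z^\circ$ and defines $\psi\circ g$. These maps are pairwise distinct. So $|\Bir(X)|$ is at most the number of components of $Z$.
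\end{proof}

Let $M_p(v)$ be the largest order of $\Bir(X)$ among smooth projective surfaces $X$ of general type in characteristic $p$ with $\vol(X)\leq v$.

\begin{cor}\label{growth}
For all $v\geq Q_p^{\,4}$,
$$
\frac{\log Q_p}{4}\;v^{\gamma_p}\ \leq\ \log M_p(v)\ \leq\ (100v+8)\log(25v).
$$
In particular, for fixed $p$, the function $\log\log M_p(v)$ has order of magnitude $\log v$.
\end{cor}
\begin{proof}
The upper bound is Proposition~\ref{upper} with $n=2$ and $m=5$. For the lower bound, let $Q=Q_p$ and choose $s\geq3$ with $Q^{s+1}\leq v<Q^{s+2}$. The surface $S_{Q,s}$ has volume less than $v$ and at least $Q^{2^s}$ automorphisms, while $v^{\gamma_p}<2^{s+2}$.
\end{proof}

\section{Examples}
\label{s5}
Table~\ref{tab} lists the first surfaces of Theorem~\ref{main} in the three smallest characteristics. For $Q=4$ we have $K_S^2=4^s-11$, so that $|\Gamma|=4^{\sqrt{K_S^2+11}}$.

\begin{table}[ht]
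\caption{The pairs $(K_S^2,\,|\Gamma|)$ for $S=S_{Q,s}$}
\label{tab}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c||c|c|c|c|}
\hline
$p$ & $Q$ & $s=3$ & $s=4$ & $s=5$ & $s=6$\\
\hline\hline
$2$ & $4$ & $(53,\,2^{16})$ & $(245,\,2^{32})$ & $(1013,\,2^{64})$ & $(4085,\,2^{128})$\\
\hline
$3$ & $9$ & $(4248,\,3^{16})$ & $(39240,\,3^{32})$ & $(354168,\,3^{64})$ & $(3188520,\,3^{128})$\\
\hline
$5$ & $5$ & $(224,\,5^{8})$ & $(1224,\,5^{16})$ & $(6224,\,5^{32})$ & $(31224,\,5^{64})$\\
\hline
\end{tabular}
\end{table}

The group $\Gamma$ acts faithfully on the generic fibre of $S\rightarrow\bP^1$, a plane curve of the fixed degree $Q$. This does not conflict with Stichtenoth's theorem, because that curve is not smooth. Over $\bK(t^{1/Q})$ the function $w=x+t^{1/Q}y$ satisfies $w^Q=x+t^qy$ on its affine part. So $x$ and $y$ are linear combinations of $w$ and $w^Q$, and the affine part is a form of the additive group in the sense of Russell \cite{Ru}. In particular, $S$ is covered by rational curves.

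Next we test the threshold in Theorem~\ref{hurwitz}. For $p\geq5$, Roquette's curve $y^2=x^p-x$ has genus $(p-1)/2$ and $2p(p^2-1)$ automorphisms \cite{Ro}. Its product $X$ with a curve of genus $2$ has ample canonical class and $K_X^2=4(p-3)$. Thus $p>\vol(X)/4$, while $|\Aut(X)|$ is divisible by $p$ and grows at least like $\vol(X)^3$. Both conclusions of Theorem~\ref{hurwitz} therefore fail if $250$ is replaced by $1/4$.

Finally, fix $s$, take $Q=p$ and let $p$ grow. Then $\vol(S)<p^{s+1}$ and $|\Aut(S)|\geq p^{2^s}$. Hence a bound $c\cdot\vol^d$ for surfaces with $p>\vol^{1/(s+1)}$ is possible only if $d\geq2^s/(s+1)$.

\section{Conclusion}
\label{s6}
The question of Hacon, McKernan and Xu is now settled in every dimension. The answer is positive for curves by Stichtenoth's theorem, and negative in all higher dimensions by Corollary~\ref{answer}. For surfaces we also know the behaviour at the two extremes. The maximum $M_p(v)$ is at most linear in $v$ when $p>250v$. When $p$ is fixed, its logarithm lies between two positive powers of $v$.

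Three finer questions remain open. What is the true exponent of $v$ in $\log M_p(v)$? Corollary~\ref{growth} places it between $\gamma_p$ and $1$. Is there a polynomial bound in the range $p>\vol^{\,\eta}$ for each fixed $\eta>0$? Is there a polynomial bound, in all characteristics, for varieties that are not uniruled?

\section{Appendix: Equations of Small Degree}
\label{app}
For a closed subscheme $W\subseteq\bP^N$ let $h_W$ be the Hilbert function of its homogeneous coordinate ring. If $W$ is a variety of dimension $n$ and degree $D$, then Chardin's inequality \cite{Ch} states that
\begin{equation}\label{chardin}
h_W(r)\leq D\binom{r+n}{n}\qquad\text{for all } r\geq 1 .
\end{equation}
We combine it with the classical lower bound that comes from hyperplane sections.

\begin{lemma}\label{lower}
A non-degenerate variety $W'\subseteq\bP^N$ of dimension $e\geq1$ satisfies
$$
h_{W'}(r)\geq\binom{r+e}{e}+(N-e)\binom{r+e-1}{e}\qquad\text{for all } r\geq1 .
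$$
\end{lemma}
\begin{proof}
Cut $W'$ successively by $e$ general hyperplanes. By Bertini's theorem, the sections of positive dimension are integral. If $Y$ is integral and non-degenerate, then $H^0(\mathcal I_Y(1))=H^1(\mathcal I_Y)=0$, so its section $Y\cap\Pi$ spans the hyperplane $\Pi$. Hence the last section is a finite scheme $\Sigma$ spanning $\bP^{N-e}$. It satisfies $h_\Sigma(0)=1$ and $h_\Sigma(j)\geq N-e+1$ for $j\geq1$.

At each step $h_Y(j)-h_Y(j-1)\geq h_{Y\cap\Pi}(j)$. Therefore $h_{W'}(r)$ is at least the coefficient of $T^r$ in $\big(1+(N-e)T\big)/(1-T)^{e+1}$.
\end{proof}

\begin{lemma}\label{equations}
Let $W\subseteq\bP^N$ be a non-degenerate variety of dimension $n\geq1$ and degree $D$, with homogeneous ideal $I$. There is an integer $r\geq1$ such that
$$
rN\leq(n^2+2n+2)\,D
$$
and $W$ is an irreducible component of the zero set of $I_r$.
\end{lemma}
\begin{proof}
If $N=n$, take $r=1$. Otherwise put
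$$
r=\left\lfloor\frac{(n+1)(D-1)}{N-n}\right\rfloor+1 .
$$
We have $N/(N-n)\leq n+1$, and $N\leq D+n-1$ because $W$ is non-degenerate. So
$$
rN\leq(n+1)^2(D-1)+D+n-1\leq(n^2+2n+2)\,D .
$$

Suppose that $W$ is not a component of the zero set of $I_r$. Then this zero set contains a variety $W'\supset W$ of dimension $n+1$. The variety $W'$ is non-degenerate, and $h_{W'}(r)=h_W(r)$. By Lemma~\ref{lower} and the choice of $r$,
$$
h_{W'}(r)\geq\binom{r+n}{n}+(N-n)\binom{r+n}{n+1}
=\binom{r+n}{n}\Big(1+\frac{(N-n)\,r}{n+1}\Big)>D\binom{r+n}{n}.
$$
This contradicts \eqref{chardin}.
\end{proof}

\end{document}
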